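\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sh}{\operatorname{Sh}}

\begin{document}

\title[Cohomological dimension of locally symmetric varieties]{The coherent cohomological dimension of locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

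\begin{abstract}
We prove that the quotient of an $n$--dimensional bounded symmetric domain by an arithmetic group of $\Q$--rank $r$ has coherent cohomological dimension exactly $n-r$. There is no restriction on the type of the group or on the level. In particular formal modular forms converge whenever $r\ge 2$. We use Fourier--Jacobi expansions to show that any cohomology above degree $n-r$ would come from a local system, and then apply the vanishing theorem of Borel and Serre.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the cohomology of coherent sheaves on non--compact Shimura varieties. We begin with the invariant to be computed; a general reference is \cite{H1}. The {\sl coherent cohomological dimension} $\cd(X)$ of an $n$--dimensional variety $X$ is the largest integer $q$ such that $H^q(X,\mc F)\neq0$ for some coherent algebraic sheaf $\mc F$. It is $0$ exactly when $X$ is affine, by Serre's theorem, and it is $n$ exactly when $X$ is complete, by Lichtenbaum's theorem. For smooth $X$ over $\C$ the algebraic de Rham complex gives
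\begin{equation}\label{derham}
H^m(X,\C)=0\qquad\text{for } m>n+\cd(X).
\end{equation}
In general one cannot go back from topology to coherent sheaves: Serre found a non--affine surface which is biholomorphic to $\C^*\times\C^*$. For open subsets of projective space, on the other hand, Ogus \cite{Og} showed that $\cd$ is determined by topological data.

Now let $G$ be a semisimple group over $\Q$ whose symmetric space $\DD$ is a bounded symmetric domain, and let $\Gamma$ be an arithmetic subgroup acting holomorphically. The {\sl locally symmetric variety} $X=\Gamma\backslash\DD$ is quasi--projective \cite{BB}. We put
$$
n=\dim X,\qquad r=\operatorname{rank}_\Q G .
$$
Borel and Serre \cite{BS} proved that $\Gamma$ has virtual cohomological dimension $2n-r$. In view of \eqref{derham} one may ask whether the coherent analogue $\cd(X)=n-r$ holds.

For $r\le 1$ the upper bound is classical. For higher rank the literature contains several results which point in this direction. Van der Geer \cite{vdG} showed that a complete subvariety of the moduli space $\mc A_g$ has codimension at least $g$. Over $\C$ this bound is not attained for $g\geq 3$ \cite{KS}, so complete subvarieties do not suffice to detect $n-r$. The weaker inequality $\cd(X)\le n-2$ implies that formal modular forms along the boundary converge. Bruinier and Raum \cite{BR1} proved automatic convergence for the full Siegel modular group and deduced Kudla's modularity conjecture; see \cite{Po} for another approach and \cite{Ra} for Hermitian modular forms. In \cite{BR2} they treat arbitrary arithmetic subgroups of the symplectic group under a hypothesis on the affine covering number, which they verify for $2\le g\le4$. Coherent cohomology in low degrees is the subject of Lan's higher Koecher principle \cite{La}. We answer the question in all cases:

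\begin{theorem}\label{MT}
Every locally symmetric variety $X$ of dimension $n$ and $\Q$--rank $r$ satisfies $\cd(X)=n-r$.
\end{theorem}

For Hilbert--Siegel varieties of genus $g$ over a field of degree $d$ the value is $dg(g+1)/2-g$. For a Hermitian form of signature $(p,q)$ and Witt index $r$ over an imaginary quadratic field it is $pq-r$. It is $n-2$ for a rational quadratic form of signature $(n,2)$ with $n\ge5$, and $24$ for Baily's modular variety of type $E_7$. We draw two consequences.

\begin{cor}\label{formal}
Let $Z$ be any projective compactification of $X$ and $\widehat Z$ its formal completion along $Z\setminus X$. Let $\mc F$ be a coherent sheaf on $Z$ which is locally free on $X$, and assume that $\Gamma$ is neat. Then
$$
H^j(Z,\mc F)\longrightarrow H^j(\widehat Z,\widehat{\mc F})
$$
is bijective for $j<r-1$ and injective for $j=r-1$. In particular, if $r\ge2$, every formal modular form, scalar or vector valued, is a modular form.
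\end{cor}

\begin{cor}\label{charp}
Spread $X$ out over a finitely generated subring $R\subset\C$. Then the geometric fibres over a dense open subset of $\operatorname{Spec}R$ have $\cd\le n-r$. In particular, for given $g$ and almost all primes $p$, one has $\cd(\mc A_g\otimes\ov{\mathbb F}_p)=g(g-1)/2$.
\end{cor}

Here is the strategy. The top coherent cohomology of a smooth variety is represented by a $\mc D$--module $\mc N$, which is usually very large. Assume that $\cd(X)>n-r$. We prove a growth estimate which forces $\mc N$ to be holonomic. Hecke correspondences then show that $\mc N$ is a local system, and this local system has cohomology in a degree forbidden by Borel--Serre. The passage from finiteness to topology by means of a connection is the idea of Ogus \cite{Og}.

Most of the work goes into the growth estimate. In its lowest degree it is a form of the argument of Aoki \cite{Ao} and Bruinier--Raum \cite{BR1}, according to which a Jacobi form of high vanishing order is zero. To reach higher degrees we resolve by sheaves of Jacobi forms on all boundary components at once, and we use induction on $r$. The uniformity which this induction requires comes from Totaro's theory of partially ample line bundles \cite{To}.

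The paper is organized as follows. Section 2 collects facts on boundary components and section 3 recalls partial ampleness. In section 4 we choose a toroidal compactification and formulate the statement which is proved by induction. Section 5 deals with the sheaves of Jacobi forms and section 6 contains the growth estimate. Theorem \ref{MT} and its corollaries are proved in section 7.

\section{The locally symmetric variety and its boundary}

Until section \ref{general} we assume that $G$ is adjoint and $\Q$--simple, that $r\geq1$, and that $\Gamma\subset G(\Q)\cap G(\R)^0$ is neat. We write $X^*$ for the Baily--Borel compactification. The canonical bundle of $X$ extends to an ample line bundle $\lambda$ on $X^*$ \cite[Prop.~3.4]{Mu}. For the facts (B1)--(B4) below see \cite[\S\S3--4]{BB} and \cite[Ch.~II \S\S3,5 and Ch.~III \S\S3,4,6]{AMRT}.

Let $F$ be a proper rational boundary component and $P_F$ its stabilizer. The centre $U_F$ of the unipotent radical of $P_F$ is a real vector space. It contains the lattice $\Lambda_F=\Gamma\cap U_F$ and an open self--adjoint homogeneous cone $C_F$. There are $P_F$--equivariant surjections
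$$
\pi_F:\DD\to F,\qquad \Phi_F:\DD\to C_F .
$$
We write $z+u$ for the action of $u\in U_F\otimes\C$ on the compact dual. For $z\in\DD$ the point $z+u$ lies in $\DD$ if and only if $\Phi_F(z)+\im u\in C_F$, and then $\Phi_F(z+u)=\Phi_F(z)+\im u$ and $\pi_F(z+u)=\pi_F(z)$. Let $\Lambda_F^+$ be the set of linear forms on $U_F$ which are integral on $\Lambda_F$ and non--negative on $C_F$. Let $\Gamma_F$ be the centralizer of $U_F$ in $\Gamma\cap P_F$ and put $Y_F=\Gamma_F\backslash F$. We write $F'\le F$ if $F'$ lies in the closure of $F$.

\medskip
\noindent{\bf (B1)} $Y_F$ is a locally symmetric variety. Its $\Q$--rank is $r-i(F)$ for an integer $i(F)\geq1$, which we call the {\sl depth} of $F$. If $i(F)<r$, then $Y_F$ again satisfies our standing assumptions. The rational boundary components of $F$ are the $F'<F$, and there is a finite morphism $\iota_F:Y_F^*\to X^*$. Objects attached to $F'$ as a boundary component of $F$ carry the index $F'/F$.

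\medskip
\noindent{\bf (B2)} The non--zero rational faces of $\ov C_{F'}$ are the cones $\ov C_F$ with $F\geq F'$, and each non--zero rational point of $\ov C_{F'}$ lies in exactly one such $C_F$. These faces form a projective geometry with rank function $i(F)$. In particular a sum of $m$ points from cones of depth one lies in a cone of depth at most $m$.

\medskip
\noindent{\bf (B3)} For $F'<F$ there is a rational Peirce decomposition
$$
U_{F'}=U_F\oplus U'\oplus U_{F'/F}.
$$
The last projection $y\mapsto\bar y$ is given by the action of $U_{F'}$ on $F$, and $\ov C_F=\{y\in\ov C_{F'}\mid \bar y=0\}$. A vector group $N$, defined over $\Q$, acts linearly on $U_{F'}$ and preserves $C_{F'}$. For $v\in\ov C_{F'/F}\subset \ov C_{F'}$ and $w\in N$ one has
$$
w\cdot v=v+\ell_v(w)+Q_v(w).
$$
Here the $\ell_v$ are linear and their images span $U'$, while $Q_v$ is quadratic with values in $\ov C_F$. (These are the Frobenius transformations of \cite[VI.3]{FK}.) The orbit $N\cdot v$ does not depend on the choice of the decomposition. Finally $\pi_{F'}=\pi_{F'/F}\circ\pi_F$ and
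$$
\Phi_{F'}(z)\in\Phi_F(z)+N\cdot\Phi_{F'/F}(\pi_F(z)).
$$

\medskip
\noindent{\bf (B4)} For $t>0$ consider the core
$$
K_F(t)=\{y\in C_F\mid T(y)>t\text{ for all } 0\ne T\in\Lambda_F^+\}.
$$
Given $y_0\in C_F$, it is contained in $(\Gamma\cap P_F)\cdot(y_0+C_F)$ for large $t$. Let $x\in F$, let $\Gamma_x$ be its stabilizer and let $B$ run through the small neighbourhoods of $x$ in $F$. The quotients by $\Gamma_x$ of the sets
$$
\Omega_F(B,t)=\pi_F^{-1}(B)\cap\Phi_F^{-1}(K_F(t))
$$
are the intersections with $X$ of a basis of neighbourhoods of $x$ in $X^*$. A germ of a holomorphic function at $x$ is a bounded $\Gamma_x$--invariant holomorphic function on one of these sets. Near $x$ the bundle $\lambda$ is generated by a volume form on $\pi_F^{-1}(B)$ which is invariant under $\Gamma_x$ and $U_F\otimes\C$. We always use it to view local sections of $\lambda^k$ as functions.

\medskip
We say that something holds {\sl near $x$} if it holds on some $\Omega_F(B,t)$.

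\begin{lemma}\label{nbhd}
Let $F'<F$. Then $\pi_F$ maps $\Omega_{F'}(B,t)$ into $\Omega_{F'/F}(B,t)$. Conversely there is an $m\ge1$ such that $z\in\Omega_{F'}(B,t)$ whenever $\pi_F(z)\in\Omega_{F'/F}(B,mt)$ and $\Phi_F(z)\in K_F(t)$.
\end{lemma}

\begin{proof}
Since $\Lambda_{F'}\subset\Gamma_F$, the image of $\Lambda_{F'}$ is a sublattice of $\Lambda_{F'/F}$, say of index $m$. Together with (B3) this gives the first claim. For the second let $0\neq T\in\Lambda^+_{F'}$. If $T$ is non--zero on $U_F$, then $T(\Phi_{F'}z)\geq T(\Phi_Fz)>t$. Otherwise the inequalities $T(w\cdot v)\geq0$ force $T$ to vanish on $U'$. Then $mT\in\Lambda^+_{F'/F}$, and again $T(\Phi_{F'}z)>t$.
\end{proof}

A $\Lambda_F$--periodic holomorphic function near $x\in F$ has a Fourier--Jacobi expansion $f=\sum_Tf_T$, where $f_T(z+u)=e^{2\pi iT(u)}f_T(z)$. The set of $T$ with $f_T\neq0$ is its {\sl support}.

\begin{lemma}\label{series}
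A series $\sum f_T$ is the expansion of a bounded holomorphic function near $x$ if and only if its terms are uniformly bounded near $x$. In that case, near $x$,
$$
|f(z)|\le \mathrm{const}\cdot\sup\big\{e^{-\frac\pi2T(\Phi_Fz)}\ \big|\ f_T\ne0\big\}.
$$
\end{lemma}

\begin{proof}
Fourier coefficients are bounded by the supremum of the function. Conversely assume $|f_T|\le c$ on $\Omega_F(B,t)$ for all $T$. Then the support lies in $\Lambda_F^+$. For $z\in\Omega_F(B,2t)$ we compare with the point $z-\frac i2\Phi_F(z)$ and get $|f_T(z)|\le c\,e^{-\pi T(\Phi_Fz)}$. The convergent sum $\sum_{T\in\Lambda_F^+}e^{-\frac\pi2T(y)}$ is invariant under $\Gamma\cap P_F$ and decreases along $C_F$. By (B4) it is bounded on $K_F(t')$ for large $t'$.
\end{proof}

\section{Cohomological dimension and partial ampleness}

We will use three standard properties of $\cd$, see \cite{H1}. It may be tested on quasi--coherent sheaves, or just on the negative powers of an ample line bundle. It does not change under finite surjective morphisms. By the K\"unneth formula it is additive in products.

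If $D$ is an effective Cartier divisor on a projective variety $Z$, then
\begin{equation}\label{limit}
H^l(Z\setminus D,\mc F)=\varinjlim_M H^l(Z,\mc F(MD)).
\end{equation}

\begin{defi}
A Cartier divisor $D$ on $Z$ is {\sl $q$--ample} if for every coherent $\mc F$ one has $H^l(Z,\mc F(MD))=0$ for $l>q$ and $M\gg0$.
\end{defi}

Let $A$ be very ample. It is enough to check this for $\mc F=A^{-k}$, $k\ge1$, because every coherent sheaf has a left resolution by sums of such bundles.

\begin{theorem}[{Totaro \cite[Thms.~5.1, 6.3, 8.1]{To}}]\label{totaro}
Let $D$ be $q$--ample on a complex projective variety $Z$.
\begin{enumerate}
\item There is a $C$ with $H^l(Z,A^{-k}(MD))=0$ for $l>q$, $k\geq1$, $M\geq Ck$.
\item If $(Z,D)$ is spread out over a finitely generated ring, then on the geometric fibres over a dense open subset every coherent sheaf $\mc F$ satisfies $H^l(\mc F(MD))=0$ for $l>q$ and infinitely many $M>0$.
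\end{enumerate}
\end{theorem}

\begin{lemma}\label{regular}
In this situation there is a $C$ such that $H^l(Z,\mc F(MD))=0$ for $l>q$, whenever $\mc F$ is $m$--regular with respect to $A$, $m\geq1$ and $M\geq Cm$.
\end{lemma}

\begin{proof}
By \cite[Cor.~3.2]{Ar} there is an $m_0$, depending only on $(Z,A)$, such that $\mc F$ has a left resolution whose $\nu$--th term is a sum of copies of $A^{-m-\nu m_0}$. Only the terms with $\nu\le\dim Z$ matter. Apply Theorem \ref{totaro}(1).
\end{proof}

\section{A toroidal compactification}

We need a compactification all of whose boundary divisors lie over components of depth one. It is provided by Koecher's reduction theory \cite{Ko}. For $\mc A_g$ it is the perfect cone compactification. Let $C_F^+$ be the convex hull of the rational points of $\ov C_F$.

\begin{prop}\label{fan}
There is a subset $S\subset\bigcup_{i(F)=1}C_F$ consisting of finitely many $\Gamma$--orbits, an integer $e\geq1$, a $\Gamma$--admissible family of cone decompositions of the $C_F^+$, and a compatible $\Gamma$--invariant family of functions $\phi:C_F^+\to\R$ with the following properties, where $S_F=S\cap\ov C_F$.
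\begin{enumerate}
\item $\phi$ is concave, linear on each cone, and takes positive integral values on the non--zero points of $\Lambda_F\cap\ov C_F$.
\item $eS_F\subset\Lambda_F$ and $\phi\geq1$ on $S_F$. Each cone is generated by points $s\in S_F$ with $\phi(s)=1$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a lattice point in $C_F$ for one $F$ in each $\Gamma$--orbit of components of depth one, and let $S$ be the union of the orbits of these points. Let $K$ be the closed convex hull of $S_F+\ov C_F$. Every rational ray in $\ov C_F$ meets $K$, since it lies in the interior of a face which contains a point of $S$. The cone $C_F^+$ is covered by finitely many rational polyhedral cones up to $\Gamma\cap P_F$. Hence $K$ is a co--core, generated by an invariant set of lattice points. By \cite[Ch.~II \S5]{AMRT}, see also \cite[\S4]{Lo}, the cones over its compact faces form an admissible decomposition, and its vertices belong to $S_F$. Let $\phi$ be the homogeneous function which equals $1$ on these faces. The construction is compatible with passing to rational faces of $\ov C_F$. Finally we divide $S$ by a suitable integer $e$ to make $\phi$ integral.
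\end{proof}

By (2), a linear form $T$ on $U_F$ and a number $b>0$ satisfy
\begin{equation}\label{ineq}
T\geq b\text{ on }S_F\quad\Longleftrightarrow\quad T\geq b\,\phi\text{ on }C_F^+ .
\end{equation}
If such a $T$ is rational, it is positive on $\ov C_F\setminus\{0\}$, because otherwise it would vanish on a rational face.

Let $\pi:\ov X\to X^*$ be the corresponding toroidal compactification. It has toric singularities, so it is Cohen--Macaulay with rational singularities. The function $\phi$ defines an effective Cartier divisor $D$ with support $\ov X\setminus X$, and $-D$ is $\pi$--ample \cite[Ch.~IV \S2]{AMRT}. Moreover $\omega_{\ov X}(D_{\rm red})=\pi^*\lambda$. We omit pull--backs of line bundles from the notation. For real $b>0$ put
$$
I_b=\pi_*\mc O_{\ov X}(-\lceil bD\rceil).
$$
By \eqref{ineq}, the analytic stalk of $I_b$ at $x\in F$ consists of the functions whose support lies in $\{T\mid T\geq b\text{ on }S_F\}$.

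\begin{lemma}\label{direct}
For integers $M\geq1$ one has
$$
R\pi_*\mc O_{\ov X}(-MD)=I_M,\qquad R\pi_*\omega_{\ov X}(-MD)=I_{M+1/e}\otimes\lambda .
$$
\end{lemma}

\begin{proof}
For small rational $\eta>0$ the pair $(\ov X,D_{\rm red}-\eta D)$ is klt, and its log canonical class is $\lambda-\eta D$. The relative Kawamata--Viehweg theorem gives the first formula. In the second formula the higher direct images vanish by the same theorem on a resolution. The direct image is given by the condition $T>M$ on $S_F$, and $T(S_F)\subset\frac1e\Z$.
\end{proof}

We will prove the following statement by induction on $r$. By \eqref{limit} it implies $\cd(X)\le n-r$.

\begin{theorem}\label{ample}
The divisor $D$ on $\ov X$ is $(n-r)$--ample.
\end{theorem}

It enters the induction through the next lemma. If $X_1\to X$ is a finite \'etale cover, the same cone decompositions give a finite morphism $\rho:\ov X_1\to\ov X$. We define $I_a$ on $X_1^*$ by means of $\rho^*D$. The first formula of Lemma \ref{direct} remains valid, with the same proof.

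\begin{lemma}\label{uniform}
Assume Theorem \ref{ample} for $X$, and let $\mu$ be a line bundle on $X^*$. There is a constant $C$ such that
$$
H^j(X_1^*,I_a\otimes\mu^k\otimes\vartheta^{-1})=0\qquad\text{for }j<r,
$$
for all finite \'etale covers $X_1\to X$, all nef line bundles $\vartheta$ on $X_1^*$, and all integers $k\geq0$ and $a\geq C(k+1)$.
\end{lemma}

\begin{proof}
Choose a very ample $A$ on $\ov X$ with $A\otimes\mu^{-1}$ nef. By Lemma \ref{direct} and Serre duality our group is dual to $H^{n-j}(\ov X,\mc F(aD))$, where
$$
\mc F=\rho_*(\omega_{\ov X_1}\otimes\vartheta)\otimes\mu^{-k}.
$$
Kodaira vanishing on $\ov X_1$ gives $H^l(\mc F\otimes A^m)=0$ for $l>0$ and $m>k$. So $\mc F$ is $(k+n+1)$--regular, whatever $X_1$ and $\vartheta$ are. Now use Lemma \ref{regular}.
\end{proof}

\section{Sheaves of Jacobi forms}

In this section and the next we use the analytic topology. For coherent sheaves on projective varieties this does not change the cohomology.

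\subsection{Theta functions}

Fix a weight $k\geq0$, a component $F$, and a form $T\in\Lambda_F^+$ which is positive on $\ov C_F\setminus\{0\}$. Let $\mc J_T$ be the sheaf on $Y_F$ whose sections over an open set are the $\Gamma_F$--invariant holomorphic sections $\theta$ of $\lambda^k$ on its preimage in $\DD$ with
$$
\theta(z+u)=e^{2\pi iT(u)}\theta(z),\qquad u\in U_F\otimes\C .
$$
We extend $\mc J_T$ to $Y_F^*$ in two ways. Let $x\in F'<F$ be a boundary point. By Lemma \ref{nbhd}, a section of $\mc J_T$ on a punctured neighbourhood of $x$ in $Y_F^*$ is the same as a holomorphic function near $x$ in $\DD$ which is invariant under $\Gamma_F\cap\Gamma_x$ and has the above transformation law. Here ``punctured'' means that the boundary is removed. Such a function has an expansion $\theta=\sum\theta_{\tilde T}$ along $U_{F'}$, in which all $\tilde T$ extend $T$.

\begin{defi}
Suppose that $T\geq b>0$ on $S_F$. Then $\mc J_{T,b}$ is the sheaf on $Y_F^*$ of those sections of $\mc J_T$ which, near each boundary point $x\in F'$, are bounded and have support in $\{\tilde T\mid\tilde T\geq b\text{ on }S_{F'}\}$.
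\end{defi}

We only use $\mc J_{T,b}$ as a sheaf of vector spaces. If $i(F)=r$ there is no boundary and $\mc J_{T,b}=\mc J_T$. For the rest of this section let $i(F)<r$.

Apply Proposition \ref{fan} to $Y_F$ and denote the result by $S^F$, $\phi^F$, $D^F$. Near $x$ put $\psi=\phi^F\circ\Phi_{F'/F}$. On the toroidal compactification, $e^{-2\pi\psi}$ is comparable to the absolute value of a local equation of $D^F$. For $\zeta\in F$ near $x$ define
$$
\|\theta\|(\zeta)=\sup\big\{|\theta(z)|\,e^{2\pi T(\Phi_Fz)}\ \big|\ \pi_F(z)=\zeta\big\}.
$$
The function inside the supremum is invariant under $U_F\otimes\C$.

\begin{defi}
For an integer $a\geq1$ let $\mc G_{T,a}$ be the sheaf on $Y_F^*$ of those sections of $\mc J_T$ which, near each boundary point, satisfy $\|\theta\|=O(\psi^ce^{-2\pi a\psi})$ for some $c$.
\end{defi}

\begin{lemma}\label{theta}
Assume Theorem \ref{ample} for $Y_F$. There is a constant $C$, independent of $T$ and $k$, such that $H^q(Y_F^*,\mc G_{T,a})=0$ for $q<r-i(F)$ and $a\geq C(k+1)$.
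\end{lemma}

\begin{proof}
We have $\mc J_T=p_*\mc L\otimes\iota_F^*\lambda^k$, where $p$ is the family of abelian varieties over $Y_F$ attached to $P_F$ and $\mc L$ is a relatively ample line bundle. The expression $|\theta|e^{2\pi T\Phi_F}$ is a metric on $\mc L$ with translation invariant curvature on the fibres. A rational Levi decomposition of $P_F$ provides a section of $\pi_F$ along which $\Phi_F$ is constant, and a rational involution which acts as $-1$ on the fibres. So after a finite \'etale Galois cover $Y_1\to Y_F$ and a translation by a torsion section, the metrized bundle $\mc L$ is the pull--back of the standard symmetric theta bundle of some polarization type. The pull--back is along a period map $\tau$ from $Y_1$ to a Siegel modular variety, whose level we may take as high as we like.

We now use classical properties of theta functions \cite{Ig}. The functions $\theta[\nu;0](\tau,z)$ form a basis of $p_*\mc L$, with $d$ elements say. At high level they all transform with the automorphy factor of the theta constants $\theta_m(\tau)$ with half--integral characteristics. These constants generate a line bundle on the Satake compactification. The period map extends to $Y_1^*$ \cite{KK}, so we obtain a nef line bundle $\vartheta$ on $Y_1^*$ and an isomorphism
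$$
p_*\mc L|_{Y_1}\cong(\vartheta^{-1})^{\oplus d}.
$$
For $\theta=\sum a_\nu\theta[\nu;0]$ the expression $|a|=\max|a_\nu|\cdot\max|\theta_m|$ is a continuous norm on $(\vartheta^{-1})^{\oplus d}$ over $Y_1^*$.

Let us compare the two norms. The function $h=(\det\im\tau)^{1/4}\max|\theta_m|$ is invariant under the Siegel modular group, and on the fundamental domain it is comparable to $(\det\im\tau)^{1/4}$. On each fibre the $\theta[\nu;0]$ are orthogonal, and their $L^2$--norm is a constant times $(\det\im\tau)^{-1/4}$. They are translates of Riemann's theta function, whose supremum norm is bounded on the fundamental domain and becomes invariant after multiplication by $(\det\im\tau)^{1/4}$. Therefore
$$
c_1h^{-1}|a|\le\|\theta\|\le c_2|a|
$$
with positive constants $c_1,c_2$. The function $h$ has logarithmic growth along the boundary, so $h=O(\psi^c)$ for some $c$.

A holomorphic function of logarithmic growth has no poles. Hence on $Y_1^*$ the growth condition in the definition of $\mc G_{T,a}$ describes exactly the sheaf $(I_a\otimes\lambda^k\otimes\vartheta^{-1})^{\oplus d}$, and $\mc G_{T,a}$ is the Galois invariant part of its direct image. The claim follows from Lemma \ref{uniform} for $Y_F$ with $\mu=\iota_F^*\lambda$.
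\end{proof}

\subsection{Comparison of the two extensions}

\begin{lemma}\label{dirichlet}
Fix $y_0\in C_F$ and $\epsilon>0$. There is a $\delta>0$ with the following property. If $F'<F$, and if $\tilde T$ is a real linear form on $U_{F'}$ with $\tilde T\geq\epsilon$ on $S_{F'}$ and $\tilde T(y_0)\le2r$, then
$$
\tilde T(y)\geq\delta\,\phi^F(\bar y)\qquad\text{for all }y\in C_{F'} .
$$
\end{lemma}

\begin{proof}
By \eqref{ineq} the form $\tilde T$ is non--negative on $\ov C_{F'}$. By (B3) we have $y\in C_F+w\cdot\bar y$ for some $w\in N$. Write $\bar y=\sum c_lv_l$ with $v_l\in S^F$, $c_l\geq0$ and $\sum c_l=\phi^F(\bar y)$. We see that it suffices to prove $\tilde T(w\cdot v)\geq\delta$ for all $w\in N$ and $v\in S^F\cap \ov C_{F'/F}$. The group $\Gamma_F$ fixes $y_0$ and has finitely many orbits on the pairs $(F',v)$. So we may fix such a pair.

Choose rational coordinates $N\cong\R^d$ and an integer $e_0\ge1$ such that $v$, $\ell_v(\Z^d)$ and $Q_v(\Z^d)$ lie in $e_0^{-1}\Lambda_{F'}$. Since $y_0$ is an interior point of $C_F$, there is a $c$ with $c|h|^2y_0-Q_v(h)\in\ov C_F$ for all $h\in N$. Thus $\tilde T(Q_v(h))\le2rc|h|^2$. Choose $\eta>0$ with $4rc\eta^2\le\epsilon/(2e_0)$. By Dirichlet's approximation theorem there is an $m_0$ such that for every $w$ one finds an integer $1\le m\le m_0$ and $u\in\Z^d$ with $|u-mw|\le\eta$.

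The point
$$
v'=m^2\big((u/m)\cdot v\big)=m^2v+m\ell_v(u)+Q_v(u)
$$
is a non--zero element of $e_0^{-1}\Lambda_{F'}\cap\ov C_{F'}$. Hence $\tilde T(v')\geq\epsilon/e_0$ by \eqref{ineq}. We apply the identity
$$
(w+h)\cdot v+(w-h)\cdot v=2\,w\cdot v+2Q_v(h)
$$
with $h=u/m-w$, multiply by $m^2$, and obtain
$$
\epsilon/e_0\le\tilde T(v')\le2m^2\,\tilde T(w\cdot v)+4rc\eta^2 .
$$
So $\delta=\epsilon/(4e_0m_0^2)$ works.
\end{proof}

\begin{prop}\label{zero}
Assume Theorem \ref{ample} for $Y_F$, and fix $y_0\in C_F$ and $\epsilon>0$. There are $0<\epsilon'\le\epsilon$ and $C$ with the following property. Let $k\geq0$ and $M\geq C(k+1)$, and let $T\in\Lambda_F^+$ satisfy $T\geq\epsilon M$ on $S_F$ and $T(y_0)\le2rM$. Then
$$
H^q(Y_F^*,\mc J_{T,\epsilon M})\longrightarrow H^q(Y_F^*,\mc J_{T,\epsilon'M})
$$
is zero for $q<r-i(F)$.
\end{prop}

\begin{proof}
Take $\delta$ from Lemma \ref{dirichlet} and put $a=\lfloor\delta M/4\rfloor$ and $\epsilon'=\min(\epsilon,\delta/(8e))$. If $C$ is large, then $a-1\geq\delta M/8$ and Lemma \ref{theta} applies. It remains to show that
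$$
\mc J_{T,\epsilon M}\subset\mc G_{T,a}\subset\mc J_{T,\epsilon'M}
$$
at a boundary point $x\in F'$.

Let $\theta$ be a germ of $\mc J_{T,\epsilon M}$. We apply Lemma \ref{dirichlet} to $\tilde T/M$ for every $\tilde T$ in its support. Then Lemma \ref{series} gives
$$
|\theta(z)|\le\mathrm{const}\cdot e^{-\frac\pi2\delta M\psi(\pi_Fz)}
$$
on some $\Omega_{F'}(B,t)$. Fix $y_1\in K_F(t)$. The supremum defining $\|\theta\|(\zeta)$ may be taken over the points $z$ with $\Phi_F(z)=y_1$. For $\zeta$ near $x$ these points lie in $\Omega_{F'}(B,t)$ by Lemma \ref{nbhd}. Hence $\|\theta\|=O(e^{-2\pi a\psi})$, which is the first inclusion.

Now let $\theta$ be a germ of $\mc G_{T,a}$. Near $x$, with $y=\Phi_{F'}(z)$, we have
$$
|\theta(z)|\le\|\theta\|(\pi_Fz)\le\mathrm{const}\cdot e^{-2\pi(a-1)\phi^F(\bar y)} .
$$
So $\theta$ is bounded, and every $\theta_{\tilde T}$ obeys the same estimate. Let $s\in S_{F'}$. We replace $z$ by $z+its$ and let $t\to\infty$. As $\phi^F$ is superadditive, every $\tilde T$ in the support satisfies $\tilde T(s)\geq(a-1)\phi^F(\bar s)$. If $s\notin S_F$, then $e\bar s$ is a non--zero lattice point, and $\tilde T(s)\geq(a-1)/e\geq\epsilon'M$. If $s\in S_F$, then $\tilde T(s)=T(s)\geq\epsilon M$. This is the second inclusion.
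\end{proof}

\section{Growth of coherent cohomology}

Our goal in this section is the following injectivity statement.

\begin{theorem}\label{inject}
Assume Theorem \ref{ample} in $\Q$--rank less than $r$. There is a constant $C$ such that
$$
H^j(X^*,I_{M'}\otimes\lambda^k)\longrightarrow H^j(X^*,I_M\otimes\lambda^k)
$$
is injective for $j<r$, $k\geq0$ and all real $M'\geq M\geq C(k+1)$.
\end{theorem}

We first construct a resolution. Fix $k$ and numbers $0<b\le M'$. If $T\in\Lambda_F^+$ and $T\geq b$ on $S_F$, we define the set of {\sl short vectors}
$$
\Sh(T)=\{s\in S_F\mid T(s)<M'\}.
$$
It is finite, since $T$ is positive on $\ov C_F\setminus\{0\}$. For $p\geq0$ let $\mc P_b^p$ be the set of triples $(F,T,\sigma)$, where $T$ is such a form and $\sigma=(s_0,\dots,s_p)$ is a tuple in $\Sh(T)$ whose sum $y_\sigma$ lies in the open cone $C_F$. By (B2) and \eqref{ineq},
\begin{equation}\label{bounds}
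i(F)\le p+1,\qquad T(y_\sigma)\le(p+1)M',\qquad \phi(y_\sigma)\le(p+1)M'/b .
\end{equation}
Up to $\Gamma$ there are finitely many cones, so the last inequality leaves finitely many orbits of pairs $(F,y_\sigma)$. For each such pair there are finitely many $T$ and $\sigma$. Thus $\Gamma\backslash\mc P_b^p$ is finite. The stabilizer of $(F,T)$ acts on $U_F$ through a finite group, which is trivial because $\Gamma$ is neat. So the stabilizer of a triple is $\Gamma_F$. We define
$$
\mc K_b^p=\bigoplus_{(F,T,\sigma)\in\Gamma\backslash\mc P_b^p}\iota_{F*}\mc J_{T,b}.
$$

\begin{lemma}\label{resolution}
There is an exact sequence of sheaves on $X^*$
$$
0\to I_{M'}\otimes\lambda^k\to I_b\otimes\lambda^k\to\mc K_b^0\to\mc K_b^1\to\cdots,
$$
which is compatible with the natural inclusions when $b$ decreases.
\end{lemma}

\begin{proof}
On $X$ there is nothing to show. Let $x\in F'$ be a boundary point. A germ of $\mc K_b^p$ at $x$ is a $\Gamma_x$--equivariant family of germs $\theta_{F,T,\sigma}$ of the sheaves $\mc J_{T,b}$, indexed by the triples with $F\geq F'$. These triples form finitely many $\Gamma_x$--orbits, as the maps $\iota_F$ are finite. We expand all these functions along $U_{F'}$. A tuple $\sigma$ in $S_{F'}$ determines $F$ by (B2), and then an index $\tilde T$ determines $T=\tilde T|_{U_F}$. By Lemma \ref{series} the stalk is therefore the space of all $\Gamma_x$--equivariant families
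$$
(f_{\tilde T,\sigma}),\qquad \tilde T\geq b\text{ on }S_{F'},\quad\sigma\in\Sh(\tilde T)^{p+1},
$$
where $f_{\tilde T,\sigma}$ is a Fourier--Jacobi term of index $\tilde T$ and the whole family is uniformly bounded near $x$. For $p=-1$, with $\sigma$ the empty tuple, the same description gives the stalk of $I_b\otimes\lambda^k$.

For $p\geq-1$ define
$$
(df)_{\tilde T,(s_0,\dots,s_{p+1})}=\sum_l(-1)^lf_{\tilde T,(s_0,\dots,\widehat{s_l},\dots,s_{p+1})}.
$$
Expansions at nearby boundary points arise from those at $x$ by grouping terms, so these maps are morphisms of sheaves. For $p=-1$ the kernel consists of the series supported on the $\tilde T$ without short vectors, which is $I_{M'}\otimes\lambda^k$. If $p\geq0$ and $df=0$, then $f=dg$ with
$$
g_{\tilde T,\sigma}=\frac1{\#\Sh(\tilde T)}\sum_{s\in\Sh(\tilde T)}f_{\tilde T,(s,\sigma)},
$$
where we put $g_{\tilde T,\sigma}=0$ if $\Sh(\tilde T)$ is empty. The family $g$ is again equivariant and uniformly bounded.
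\end{proof}

\begin{proof}[Proof of Theorem \ref{inject}]
The case $j=0$ is trivial, so let $r\geq2$. By iteration we may assume $M'\le2M$. Put $\mc Q_b=(I_b/I_{M'})\otimes\lambda^k$. Lemma \ref{resolution} gives a spectral sequence
$$
E_1^{pq}(b)=H^q(X^*,\mc K_b^p)\ \Longrightarrow\ H^{p+q}(X^*,\mc Q_b).
$$
Let $0<\epsilon\le1$ and $p+q\le r-2$, and consider a triple in $\mc P^p_{\epsilon M}$. By \eqref{bounds},
$$
q<r-i(F),\qquad T(y_\sigma)\le2rM,\qquad\phi(y_\sigma)\le2r/\epsilon .
$$
By the last inequality we may choose the representatives $(F,y_\sigma)$ from a finite set which depends only on $\epsilon$. We apply Proposition \ref{zero} to each of them. This yields $0<\epsilon'\le\epsilon$ and $C(\epsilon)$ such that
$$
E_1^{pq}(\epsilon M)\longrightarrow E_1^{pq}(\epsilon'M)
$$
is zero for $p+q\le r-2$ and $M\geq C(\epsilon)(k+1)$.

Starting from $\epsilon=1$, we repeat this step $r-1$ times and arrive at some $\epsilon^*>0$. For $1\le j\le r-1$ the filtration on $H^{j-1}$ has at most $r-1$ graded pieces, and each step raises it by one. Hence
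$$
H^{j-1}(X^*,\mc Q_M)\longrightarrow H^{j-1}(X^*,\mc Q_{\epsilon^*M})
$$
is zero for $M\geq C(k+1)$. The connecting map from $H^{j-1}(\mc Q_M)$ to $H^j(I_{M'}\otimes\lambda^k)$ factors through this map, so it vanishes as well.
\end{proof}

By \eqref{limit}, Serre duality and Lemma \ref{direct} we have
\begin{equation}\label{dual}
H^{n-j}(X,\omega_X\otimes\lambda^{-k})^\vee=\varprojlim_M H^j(X^*,I_M\otimes\lambda^k),
\end{equation}
where the left hand side is algebraic cohomology.

\begin{cor}\label{growth}
Under the same assumption, for $l>n-r$ and $k\to\infty$,
$$
\dim H^l(X,\omega_X\otimes\lambda^{-k})=O(k^n).
$$
\end{cor}

\begin{proof}
By Theorem \ref{inject} the limit \eqref{dual} injects into $H^{n-l}(\ov X,\lambda^k(-MD))$ with $M=\lceil C(k+1)\rceil$. This space has dimension $O((k+M)^n)$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{From coherent sheaves to local systems}

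We return to the Zariski topology.

\begin{prop}\label{upper}
Assume Theorem \ref{ample} in $\Q$--rank less than $r$. Then $\cd(X)\le n-r$.
\end{prop}

\begin{proof}
For $r=1$ this is Lichtenbaum's theorem. Let $r\geq2$, so that $X^*\setminus X$ has codimension at least two. Put $c=\cd(X)$ and suppose $c>n-r$.

\smallskip
{\sl Step I: the module $\mc N$.} For a quasi--coherent left $\mc D_X$--module $\mc M$ let
$$
E(\mc M)={\mathbb H}^{n+c}(X,\Omega_X^\bullet\otimes\mc M)
$$
be its de Rham cohomology in degree $n+c$. All higher de Rham cohomology vanishes, so $E$ is right exact. It also commutes with direct sums. Hence $\mc M\mapsto E(\mc M)^\vee$ turns colimits into limits, and on a Grothendieck category such a functor is representable. So there is a quasi--coherent $\mc D_X$--module $\mc N$ with
\begin{equation}\label{rep}
\Hom_{\mc D_X}(\mc M,\mc N)=E(\mc M)^\vee .
\end{equation}
For coherent $\mc F$ the de Rham complex of $\mc D_X\otimes_{\mc O_X}\mc F$ is quasi--isomorphic to $\omega_X\otimes\mc F[-n]$. Therefore
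$$
\Hom_{\mc O_X}(\mc F,\mc N)=H^c(X,\omega_X\otimes\mc F)^\vee .
$$
By the definition of $c$ we have $\mc N\neq0$. Corollary \ref{growth} gives
\begin{equation}\label{sections}
\dim H^0(X,\mc N\otimes\lambda^k)=O(k^n).
\end{equation}

\smallskip
{\sl Step II: $\mc N$ is holonomic.} We can cover $X$ by affine sets $X_f=\{f\neq0\}$ which admit \'etale coordinates $x_1,\dots,x_n$, where $f\in H^0(X^*,\lambda^m)$ vanishes on the boundary. The space $\mc N(X_f)$ is the increasing union of the subspaces
$$
N_k=f^{-k}H^0(X,\mc N\otimes\lambda^{mk})|_{X_f}.
$$
Choose $k_0$ such that all $f^{k_0-1}x_l$ and $f^{k_0-1}\partial/\partial x_l$ extend to $X$. If $\xi$ is one of the operators $x_l$, $\partial/\partial x_l$, then by the Leibniz rule $f^{k+k_0}\xi f^{-k}$ is a global differential operator from $\lambda^{mk}$ to $\lambda^{m(k+k_0)}$. Hence $\xi N_k\subset N_{k+k_0}$.

So $(N_{kk_0})_k$ is an exhaustive filtration which is compatible with the Bernstein filtration of the Weyl algebra, and by \eqref{sections} it has growth $O(k^n)$. By Bernstein's criterion \cite{Be}, a module with such a filtration is finitely generated and holonomic over the Weyl algebra. The pull--back of this module along the \'etale map $X_f\to{\mathbb A}^n$ is holonomic and surjects onto $\mc N|_{X_f}$.

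\smallskip
{\sl Step III: $\mc N$ is a vector bundle.} Let $\rho:X_1\to X$ be finite \'etale. Then $\cd(X_1)=c$ and $E_{X_1}=E_X\circ\rho_*$, and $\rho^*$ is right adjoint to $\rho_*$. Hence the module attached to $X_1$ is $\rho^*\mc N$. We apply this to the two projections of a Hecke correspondence. Let $Z\subset X$ be the locus where $\mc N$ is not $\mc O_X$--coherent. By Step II it is a proper closed subset. Its preimage in $\DD$ is stable under $G(\Q)\cap G(\R)^0$, which is dense in $G(\R)^0$. So $Z$ is empty, and $\mc N$ is a vector bundle with a flat connection.

\smallskip
{\sl Step IV: the contradiction.} Let ${\mathbb V}$ be the local system of horizontal sections of $\mc N$, and let $\mc N'$ be the algebraic connection with regular singularities attached to ${\mathbb V}$ \cite{De}. The analytic isomorphism $\mc N\cong\mc N'$ is a holomorphic section of an algebraic vector bundle on $X$. The boundary has codimension at least two in the normal variety $X^*$. So the section extends to a reflexive extension of this bundle, and it is algebraic by GAGA. Thus $\mc N$ is regular, and Deligne's comparison theorem gives
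$$
E(\mc N)=H^{n+c}(X,{\mathbb V})=H^{n+c}(\Gamma,{\mathbb V}).
$$
The group $\Gamma$ has cohomological dimension $2n-r<n+c$ \cite[Thm.~11.4.4]{BS}, so $E(\mc N)=0$. By \eqref{rep} the identity of $\mc N$ is zero. This contradicts $\mc N\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ample}]
We use induction on $r$; for $r=1$ the induction hypothesis is empty. Let $j<r$ and $k\geq0$. By Proposition \ref{upper} the limit \eqref{dual} is zero. Its terms are finite dimensional, and by Theorem \ref{inject} the transition maps are eventually injective. Hence $H^j(X^*,I_b\otimes\lambda^k)=0$ for all large real $b$. By the second formula of Lemma \ref{direct} and Serre duality,
$$
H^{n-j}(\ov X,\lambda^{-k}(MD))=0\qquad\text{for }M\gg0 .
$$
There is a very ample bundle of the form $A=\lambda^{a}(-a'D)$ with $a>0$. So the condition for $(n-r)$--ampleness holds for all negative powers of $A$.
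\end{proof}

\subsection{The general case}\label{general}

We now drop the standing assumptions on $G$ and $\Gamma$.

\begin{proof}[Proof of Theorem \ref{MT}]
The variety $X$ is the image, under a finite morphism, of a product of neat quotients attached to $\Q$--simple adjoint groups. Dimension, $\Q$--rank and $\cd$ are additive, and the factors of $\Q$--rank zero are projective. So Theorem \ref{ample} gives $\cd(X)\le n-r$.

For the opposite inequality we may assume $r\geq1$ and shrink $\Gamma$. We use a standard argument with apartments, compare \cite{LS}. For neat $\Gamma$, Borel--Serre duality \cite[Thm.~11.4.2]{BS} identifies $H^{2n-r}(X,\C)$ with the $\Gamma$--coinvariants of the Steinberg module. This module is a subspace of the vector space with basis $(G/P)(\Q)$, where $P$ is a minimal parabolic $\Q$--subgroup. Take a non--zero element of it, for instance the class of an apartment. Embed $G/P$ equivariantly into a projective space. The finitely many rational points which occur in our element stay distinct modulo a large prime $\ell$. If $\Gamma$ is contained in the principal congruence subgroup of level $\ell$, they lie in different $\Gamma$--orbits. Then the element is non--zero in the coinvariants. So $H^{2n-r}(X,\C)\neq0$, and \eqref{derham} gives $\cd(X)\geq n-r$.
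\end{proof}

\subsection{Formal modular forms and reduction modulo $p$}

\begin{proof}[Proof of Corollary \ref{formal}]
Let $I$ be the ideal of $Z\setminus X$. By duality for coherent cohomology with compact supports \cite{H2}, the space $\varprojlim H^j(Z,I^m\mc F)$ is dual to $H^{n-j}(X,\omega_X\otimes\mc F^\vee)$. By Theorem \ref{MT} it vanishes for $j<r$. Now pass to the limit in the long exact sequences of $I^m\mc F\to\mc F\to\mc F/I^m\mc F$. This preserves exactness, since all terms are finite dimensional.
\end{proof}

\begin{proof}[Proof of Corollary \ref{charp}]
Products and finite covers spread out, so we may return to the standing assumptions. Then the bound follows from Theorem \ref{ample}, Theorem \ref{totaro}(2) and \eqref{limit}. For $\mc A_g$ in characteristic $p$ the bound is attained, because the locus of $p$--rank zero is complete of dimension $g(g-1)/2$, see \cite{vdG}.
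\end{proof}

\begin{rem}
Under the standing assumptions, and for $r\geq2$, Lemma \ref{uniform} gives a finite form of automatic convergence: there is a constant $C$ such that
$$
H^0(X^*,\lambda^k)\longrightarrow H^0(X^*,\lambda^k\otimes\mc O/I_M)
$$
is bijective for all $k\ge0$ and $M\geq C(k+1)$. Thus modular forms are the same as their boundary expansions, truncated at an order linear in the weight. Our proof gives no value for $C$, and it does not bound the exceptional primes in Corollary \ref{charp}.
\end{rem}

\end{document}
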